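# Siu's theorem and uniqueness of tangents for convex sphere-transitive elliptic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an analogue of Siu's analyticity theorem for all convex, sphere-transitive cone subequations of Riesz characteristic $p\ge2$. Unless the subsolutions are plurisubharmonic for some complex structure, which is Siu's case, the set where the density is at least $c>0$ is a locally finite union of affine subspaces. This applies in particular to quaternionic and octonionic plurisubharmonic functions. For every $p$ we show that tangents are homogeneous. They are unique if $p\neq2$, and they are multiples of the Riesz kernel unless the equation is subordinate to a Hopf fibration.

## 1. Introduction

### 1.1. Setting

We work in the class of Harvey–Lawson [HL1, HL2] and Chu [C]. Let $n\ge2$. Let $F\subsetneq \mathrm{Sym}(\mathbb R^n)$ be a closed convex cone that contains the positive semidefinite matrices. Assume that $F$ is invariant under a group $G\subset O(n)$ acting transitively on the unit sphere $\mathbb S$. A function $u$ on an open set $\Omega$ is *$F$-subharmonic* if $D^2u\in F$ in the viscosity sense and $u\not\equiv-\infty$ on each component.

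Write $P$ for orthogonal projections. The *Riesz characteristic* is $p=\max\{t:I-tP_{\mathbb Re}\in F\}\in[1,n]$, where $e\in\mathbb S$. The *Riesz kernel* $K(r)$ is $r^{2-p}$, $\log r$ or $-r^{2-p}$, according as $p<2$, $p=2$ or $p>2$.

Let $M(u,x,r)$ and $S(u,x,r)$ be the maximum and the mean of $u$ on $\partial B_r(x)$. Both are convex functions of $K(r)$. Their limiting slopes as $r\to0$ are the *densities* $\Theta^M(u,x)$ and $\Theta^S(u,x)$. Throughout, $\Theta$ denotes either one, and
$$E_c(u)=\{x:\Theta(u,x)\ge c\},\qquad c>0 .$$

The *tangents* to $u$ at $x$ are the $L^1_{\rm loc}$ cluster points, as $r\to0$, of
$$r^{p-2}\big(u(x+r\,\cdot)-u(x)\big),\qquad u(x+r\,\cdot)-M(u,x,r),\qquad r^{p-2}u(x+r\,\cdot)$$
in the same three cases. A tangent is *homogeneous* if it is fixed by these rescalings at $0$. *Strong uniqueness* holds for $F$ if every tangent equals $\Theta(u,x)K(|\cdot|)$.

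### 1.2. Previous results

For plurisubharmonic functions, Siu [S] proved that $E_c$ is a complex analytic set. Kiselman [K1] showed that their tangents need not be unique.

Harvey and Lawson [HL1] proved that tangents always exist, and that strong uniqueness makes $E_c$ discrete. They proved strong uniqueness for $O(n)$-invariant cones and their complex and quaternionic counterparts, except the three Monge–Ampère cones. For cones defined by a family of $p$-planes, they proved homogeneity, uniqueness when $p>2$, and strong uniqueness under a transitivity condition [HL2].

Chu [C] bounded the dimensions of the singular strata assuming homogeneity of tangents, and proved their rectifiability assuming uniqueness. He also obtained Minkowski estimates. Chu and McCleerey [CM] proved a constancy theorem of Siu type for $m$-subharmonic functions along a given compact complex submanifold.

Quaternionic and octonionic plurisubharmonic functions were introduced by Alesker [A1, A2], and their Lelong numbers in [WW, W]. To my knowledge, the best previous description of $E_c$ for these functions was that it is closed and rectifiable, with locally finite $(n-p)$-dimensional Minkowski content [C].

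### 1.3. New results

Let $\mathbb K\in\{\mathbb R,\mathbb C,\mathbb H,\mathbb O\}$ have orthonormal basis $e_0=1,e_1,\dots,e_{d-1}$. Let $m\ge2$, with $m=2$ if $\mathbb K=\mathbb O$. A *line* in $\mathbb K^m$ is a set $v\mathbb K$ with $v\ne0$ if $\mathbb K\ne\mathbb O$. In $\mathbb O^2$ the lines are the sets $\{(q,aq):q\in\mathbb O\}$ and $0\times\mathbb O$. Let $\ell(v)$ be the line through $v\neq0$.

Choose weights $1=b_0\ge b_1\ge\dots\ge b_{d-1}\ge0$. We require $b_1>0$ for $\mathbb C$, $b_2>0$ for $\mathbb H$, and $b_1=\dots=b_7>0$ for $\mathbb O$. Define real symmetric matrices
$$Q(v)=\sum_\alpha b_\alpha\,(ve_\alpha)(ve_\alpha)^T\quad(\mathbb K\ne\mathbb O),\qquad Q(v)=(1-b_1)vv^T+b_1|v|^2P_{\ell(v)}\quad(\mathbb K=\mathbb O).$$
The *Hopf cone*
$$F_{\mathbb K,b}=\{A:\operatorname{tr}(AQ(v))\ge0\text{ for all }v\ne0\}$$
has Riesz characteristic $\sum b_\alpha$. When all $b_\alpha=1$, its subsolutions are the $\mathbb K$-plurisubharmonic functions. We say that $F$ has *type $\mathbb K$* if, in suitable orthonormal coordinates, it lies in a cone $F_{\mathbb K,b}$ of the same Riesz characteristic.

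**Theorem A.** *Let $p\ge2$, let $u$ be $F$-subharmonic on $\Omega$, and let $c>0$.*

1. *If $F$ has none of the types $\mathbb C,\mathbb H,\mathbb O$, then $E_c(u)$ is discrete.*
2. *If $F$ has type $\mathbb K=\mathbb H$ or $\mathbb O$, then in every ball $B\Subset\Omega$ the set $E_c(u)$ coincides with a finite union of affine $\mathbb K$-subspaces.*
3. *If $p>2$ and $U$ is the tangent to $u$ at $a$, then $E_c(u)=a+E_c(U)$ near $a$.*

In the remaining case, type $\mathbb C$, we have $p=2$ and $u$ is plurisubharmonic, so Siu's theorem applies. Thus **$E_c(u)$ is a real analytic set for every $F$ with $p\ge2$.**

**Theorem B.** *Let $F$ be arbitrary.*

1. *Every tangent is homogeneous.*
2. *If $p\ne2$, tangents are unique.*
3. *Strong uniqueness holds unless $F$ has type $\mathbb R,\mathbb C,\mathbb H$ or $\mathbb O$.*

*Strong uniqueness fails for some $F$ with given $(n,p)$ exactly in the following cases:*
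$$p=1;\qquad p\le2,\ n\in\{4,6,8,\dots\};\qquad p\le4,\ n\in\{8,12,16,\dots\};\qquad p\le8,\ n=16.$$

Kiselman's examples show that $p\neq 2$ is needed in (2). Theorem B removes the homogeneity hypothesis from [C], and also the uniqueness hypothesis when $p>2$.

Theorem A strengthens rectifiability to flatness. For $0\le k<n$, let $\mathcal S^k(u)$ be the set of points at which no tangent is translation invariant along a real $(k+1)$-plane.

**Corollary C.** *In cases (1) and (2) of Theorem A, $\mathcal S^k(u)$ lies in a countable union of affine subspaces of real dimension at most $k$.*

Section 3 proves Theorem B by finding one linear equation that all tangents satisfy. Section 4 reduces Theorem A to a propagation statement for sequences of poles. That statement is proved for $p>2$ in Section 5, and by a different method for $p=2$ in Section 6.

## 2. Preliminaries

### 2.1. Potential theory

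Let $F^\circ=\{Q:\operatorname{tr}(AQ)\ge0\text{ for all }A\in F\}$. We use the following facts from [HL1, §§6–11, 15] and classical potential theory.

**(P1)** The $F$-subharmonic functions are the subharmonic functions with $\operatorname{tr}(QD^2u)\ge0$ in distributions for all $Q\in F^\circ$. One example is $K(|x|)$. The class is preserved by mollification and by $L^1_{\rm loc}$ limits. On a connected open set, a sequence that is locally uniformly bounded above either tends locally uniformly to $-\infty$ or has an $L^1_{\rm loc}$-convergent subsequence. An inequality between subharmonic functions that holds almost everywhere holds everywhere.

**(P2)** $M$ and $S$ are nondecreasing convex functions of $K(r)$. If $u_j\to u$ in $L^1_{\rm loc}$ and $x_j\to x$, then $M(u_j,x_j,r)\to M(u,x,r)$, and likewise for $S$. Hence $\limsup\Theta(u_j,x_j)\le\Theta(u,x)$, and $E_c$ is closed. If $p=2$, then $\Theta^M=\Theta^S$. If $p<2$, then $u$ is continuous.

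**(P3)** Every sequence of rescalings with $r\to0$ has a convergent subsequence. Each tangent $U$ to $u$ at $x$ satisfies
$$M(U,0,r)=\Theta^M(u,x)K(r),\qquad S(U,0,r)=\Theta^S(u,x)K(r)+C,$$
with $C=0$ if $p\neq2$.

### 2.2. Hopf geometry

A *$\mathbb K$-subspace* is $\{0\}$ or a real subspace that is a union of lines. Its orthogonal complement is again a $\mathbb K$-subspace. In $\mathbb O^2$ these subspaces are $\{0\}$, the lines, and $\mathbb O^2$.

Let $G_{\mathbb K}=O(m),U(m),Sp(m),Spin(9)$ in the four cases. This group permutes the lines; see [GWZ, Z] for this and for (G1).

**(G1)** $G_{\mathbb K}$ acts transitively on $m$-tuples of unit vectors lying in mutually orthogonal lines. In particular, the subgroup $\mathbb T$ preserving each coordinate line is transitive on $\{|q_1|=\dots=|q_m|=1\}$. It commutes with real diagonal matrices.

**(G2)** We have $hQ(v)h^T=Q(hv)$ for $h\in G_{\mathbb K}$ and for $h\in GL(m,\mathbb R)$. Hence these maps preserve $F_{\mathbb K,b}$-subharmonicity.

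Only the case of real matrices on $\mathbb O^2$ needs comment. Such a matrix sends $(q,aq)$ to $(c_1q,c_2q)$ with $c_1,c_2\in\mathbb R+\mathbb Ra$. Any two octonions generate an associative algebra, so the matrix maps each line conformally onto a line. This gives the identity.

**(G3)** If $v\in\mathbb R^m\subset\mathbb K^m$, then $\operatorname{tr}(Q(v)D^2f)=\sum_\alpha b_\alpha D^2f(ve_\alpha,ve_\alpha)$, also for $\mathbb K=\mathbb O$.

For a proper $\mathbb K$-subspace $V$, the function $K(\operatorname{dist}(x,V))$ is $F_{\mathbb K,b}$-subharmonic. Indeed, by (G1) we may take $V$ to be a coordinate subspace. The function is then a limit of functions $K(|hx|)$ with $h$ real and diagonal.

## 3. Tangents

### 3.1. An extremal linear operator

We use the Montgomery–Samelson–Borel classification of groups transitive on spheres [B, 7.13], [Z]. After passing to a transitive subgroup of the closure of $G$ and changing orthonormal coordinates, one of the following holds.

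**(a)** $G=SO(n)$, $G_2$ or $Spin(7)$, and the stabilizer $G_e$ acts irreducibly on $e^\perp$.

**(b)** $G=SU(m)$ with $m\ge3$, $Sp(m)$ with $m\ge1$, or $Spin(9)$, acting on $\mathbb C^m$, $\mathbb H^m$ or $\mathbb O^2$. Then $e^\perp$ is the sum of the *vertical* space $\ell(e)\cap e^\perp$ and the *horizontal* space $\ell(e)^\perp$. The vertical $G_e$-module is trivial in the first two cases and irreducible in the third. The horizontal module, if nonzero, is irreducible and does not occur in the vertical one.

In these cases every nonzero invariant vector field on $\mathbb S$ is multiplication by an imaginary complex number or quaternion. In particular it is a Killing field.

By duality and invariance, $p$ is the minimum of $\operatorname{tr}Q/\lambda_{\max}(Q)$ over $F^\circ\setminus\{0\}$. So there is $Q\in F^\circ$ with
$$0\le Q\le I,\qquad Qe=e,\qquad \operatorname{tr}Q=p .$$
Averaging over $G_e$ preserves these properties. After averaging, $Q_{ge}=gQg^{-1}$ defines a smooth field $Q_\sigma\in F^\circ$ on $\mathbb S$. Let $Q'_\sigma$ be its restriction to $T_\sigma\mathbb S$. In polar coordinates $x=r\sigma$,
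$$Lu:=\operatorname{tr}(Q_\sigma D^2u)=u_{rr}+\frac{p-1}{r}u_r+\frac1{r^2}\Lambda u,\qquad \Lambda f=\operatorname{tr}(Q'\nabla_{\mathbb S}^2f).$$
By mollification, $Lu\ge0$ off the origin for every $F$-subharmonic $u$.

**Lemma 3.1.** *The operator $\Lambda$ is symmetric and nonpositive, and its smooth eigenfunctions span a dense subspace of $C(\mathbb S)$. Either its kernel on smooth functions consists of the constants, or $F$ has one of the four types.*

*Proof.* The vector field $X=\operatorname{div}Q'$ is invariant, hence Killing. Since $Q'$ is symmetric, $\int|X|^2=-\int\langle Q',\nabla X\rangle=0$. Therefore
$$\int g\,\Lambda f=-\int\langle Q'\nabla f,\nabla g\rangle .$$
The $G$-isotypic components of $L^2(\mathbb S)$ are finite-dimensional spaces of smooth functions. They are preserved by $\Lambda$, and their sum is dense in $C(\mathbb S)$. This proves the first assertion.

If $p=1$, then $Q'=0$ and $F$ has type $\mathbb R$. Assume $p>1$, and let $\Lambda f=0$. Then $df$ vanishes on the range of $Q'\ne0$.

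In case (a), $Q'$ is a positive scalar, so $f$ is constant.

In case (b), $Q'$ preserves the vertical and horizontal spaces and is scalar on the latter. Suppose first that $Q'$ is nonzero on the horizontal space. If $x,y$ are unit vectors in orthogonal lines, the great circle through them is horizontal, by (G1). Thus $f(x)=f(y)$. Varying $x$ within its line shows that $df$ also vanishes vertically, so $f$ is constant.

Otherwise $Q'$ is vertical. For $SU(m)$ and $Spin(9)$, this means that $F$ has type $\mathbb C$ and type $\mathbb O$, respectively. For $Sp(m)$, diagonalize $Q'_e$ on $e\cdot\operatorname{Im}\mathbb H$. Rank one gives type $\mathbb C$. Rank at least two gives type $\mathbb H$ if $m\ge2$. If the rank is at least two and $m=1$, then $f$ is annihilated by two independent left-invariant fields on $S^3$ and by their bracket, so it is constant. ∎

### 3.2. Proof of Theorem B

Let $U$ be a tangent to $u$ at $0$. The distribution $LU$ is a nonnegative measure on $\mathbb R^n\setminus\{0\}$. By (P3) and the symmetry of $\Lambda$, it annihilates radial test functions. Hence $LU=0$.

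By (P3), the function $Z=\Theta^M(u,0)K(|x|)-U$ is nonnegative and has spherical means $Cr^{2-p}$. It also satisfies $LZ=0$. If $\Lambda f=-\lambda f$, the coefficient $a(r)=\int Z(r\sigma)f(\sigma)\,d\sigma$ therefore satisfies
$$a''+\frac{p-1}{r}a'=\frac{\lambda}{r^2}a,\qquad |a(r)|\le C_fr^{2-p}\qquad(0<r<\infty).$$
For $\lambda>0$, the solutions of the equation are spanned by two distinct powers $r^\zeta$ with $\zeta(\zeta+p-2)=\lambda$. Neither exponent equals $2-p$, so the bound forces $a=0$. For $\lambda=0$, the solutions are spanned by $1$ and $K$, and the bound forces $a$ to be a multiple of $r^{2-p}$.

Thus $Z=r^{2-p}z(\sigma)$, with $z$ orthogonal to all eigenfunctions having $\lambda>0$. This proves (1). With Lemma 3.1 it also proves (3).

For (2), normalize $u(0)=0$ if $p<2$. Let $f\ge0$ be smooth with $\Lambda f=0$. Since $Lu\ge0$, the function $A(r)=\int u(r\sigma)f(\sigma)\,d\sigma$ agrees almost everywhere with a convex function of $K(r)$. As $r\to0$, either $K(r)\to-\infty$, or both $A(r)$ and $K(r)$ tend to $0$. In each case $A(r)/K(r)$ has a limit $l_f$. Consequently every tangent satisfies
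$$\int U(r\sigma)f(\sigma)\,d\sigma=l_fK(r).$$
Every smooth element of $\ker\Lambda$ is a difference of two such functions $f$. So all tangents have the same eigenfunction coefficients, and they coincide.

Finally, the listed pairs $(n,p)$ are exactly those of the Hopf cones. For each Hopf cone, $K(|q_1|)$ is its own tangent and is not radial. ∎

Theorem A(1) now follows as in [HL1]. If $x_j\to a$ in $E_c\setminus\{a\}$, rescale at $a$ by $|x_j-a|$. By (P2), some tangent has positive density at a unit vector, which strong uniqueness excludes. Part (3) is also immediate in this case.

## 4. Reduction to propagation of poles

From now on $\mathbb K=\mathbb H$ or $\mathbb O$. We may assume $F=F_{\mathbb K,b}$, and we write $\mathcal F$ for the class of $F$-subharmonic functions.

By mollification, the restriction of $f\in\mathcal F$ to an affine line parallel to $\ell$ is, on each component, either $-\infty$ or a subsolution for the cone
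$$F_\ell=\{A\in\mathrm{Sym}(\ell):\operatorname{tr}(AQ(v))\ge0\text{ for all }v\in\ell\setminus\{0\}\}.$$
This cone is sphere-transitive and has characteristic $p$. In particular, the restriction is subharmonic or $-\infty$.

If $p>2$, strong uniqueness holds for $F_\ell$. For $\mathbb H$ this is Theorem B with $n=4$. For $\mathbb O$ the cone is $SO(8)$-invariant, so case (a) of Section 3 applies.

Put $V_k=\mathbb K^k\times\{0\}\subset\mathbb K^m$.

**Proposition 4.1.** *Let $p\ge2$, and let $u\in\mathcal F$ satisfy $u\le0$ on $B_{4m}(0)$. Let $1\le k\le m$. Suppose that $x_j\in V_k\cap E_c(u)$ tend to $0$, that their first $k$ coordinates are nonzero, and that*
$$|x_{j,i+1}|/|x_{j,i}|\to0\qquad(1\le i<k).$$
*Then $V_k\cap B_1(0)\subset E_c(u)$.*

To deduce Theorem A(2), we use a version of the familiar fact that locally conical sets are polyhedra. Call a relatively closed set $E\subset\Omega$ *locally conical* if, near each $a\in E$, it coincides with $a+C_a$ for a set $C_a$ invariant under all real scalars.

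**Lemma 4.2.** *A locally conical set coincides, in each ball $B\Subset\Omega$, with a finite union of affine subspaces.*

*Proof.* A nontrivial segment in $E$ extends within $E$ past any endpoint lying in $\Omega$. Therefore, if $E\cap B$ contains a nonempty open piece of an affine subspace $V$, it contains $V\cap B$. By compactness, it suffices to show that each $C_a$ is a finite union of linear subspaces.

We use induction on the ambient dimension, the case of dimension one being clear. By dilation, $C_a$ is locally conical in $\mathbb R^n$. So is its intersection with any affine hyperplane. Apply the induction hypothesis in the hyperplanes tangent to $\mathbb S$. Near each point of $C_a\cap\mathbb S$, the set $C_a$ is then a finite union of linear subspaces through that point. By the extension property, these subspaces lie entirely in $C_a$. Compactness of $C_a\cap\mathbb S$ finishes the proof. ∎

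**Proof of Theorem A(2), given Proposition 4.1.** Fix a point of $E=E_c(u)$. After translating, rescaling and subtracting a constant, we may assume that the point is $0$ and that $u\le0$ on $B_{4m}$.

Let $x_j\to0$ in $E\setminus\{0\}$. Pass to a subsequence along which $x_j/|x_j|$ converges, and take the line through the limit as the first coordinate line. Project onto its orthogonal complement and repeat. Stop when the projections vanish for infinitely many $j$.

By (G1), this puts a subsequence in the position of Proposition 4.1. Hence $\ell(x_j)\cap B_1\subset E$ along that subsequence. The sequence was arbitrary, so $\ell(x)\cap B_1\subset E$ for all sufficiently small nonzero $x\in E$.

Thus $E$ is locally conical, and each $C_a$ is $\{0\}$ or a union of lines. Apply Lemma 4.2. Each maximal subspace $a+V$ of the resulting union has a point $x\in B$ lying in no other one. Then $V=C_x$, so $V$ is a $\mathbb K$-subspace. ∎

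## 5. Propagation when $p>2$

Put $\gamma=p-2$, so that $K(r)=-r^{-\gamma}$.

### 5.1. Normal tangents

**Lemma 5.1.** *Let $f\in\mathcal F$ satisfy $f\le0$ on a convex open set $\Omega$ meeting a proper $\mathbb K$-subspace $V$. Write $x=x'+x''\in V\oplus V^\perp$. As $\rho\to0$, the functions $\rho^\gamma f(x'+\rho x'')$ converge in $L^1_{\rm loc}((V\cap\Omega)+V^\perp)$ to a function $N_Vf\in\mathcal F$. Moreover:*

*(i) $N_Vf$ is independent of $x'$, and has the form $\vartheta(\ell(x''))K(|x''|)$ almost everywhere;*

*(ii) for each $\varepsilon\in(0,1)$, we have $f\le(1-\varepsilon)N_Vf$ near $V\cap\Omega$.*

*Proof.* The rescaled functions are nonpositive. For $a\in V\cap\Omega$, their maxima on a fixed small ball $B_r(a)$ are at least $\rho^\gamma M(f,a,\rho r)$, which is bounded below. So they are precompact.

We identify a limit $N$ by slicing, as in [HL2]. For almost every pair $(x',\ell)$ with $\ell\subset V^\perp$, the restriction of $f$ to $x'+\ell$ is not identically $-\infty$. Let $\vartheta(x',\ell)$ be its density at $x'$. Strong uniqueness for $F_\ell$ and Fubini's theorem give
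$$N(x)=\vartheta(x',\ell(x''))K(|x''|)\quad\text{a.e.}\tag{5.1}$$
So the limit does not depend on the subsequence.

If $\overline{B_R(x')}\subset\Omega$ and $|x''|<R$, convexity of the maximum function on the line gives
$$f(x)\le\vartheta\cdot\big(K(|x''|)-K(R)\big)=\big(1-(|x''|/R)^\gamma\big)N(x)\quad\text{a.e.}$$
This proves (ii).

It remains to prove independence of $x'$. Convolve $N$ with smooth approximate identities on the translations of $V$ and on the subgroup of $G_{\mathbb K}$ preserving $V$. This preserves $\mathcal F$ and the form (5.1). By (G1), we may thus assume that $N$ is smooth off $V$.

Fix $0\ne\xi\in V$ and a point $x$ with $x''\neq0$. By (G1), we may assume that $\xi$ and $x''$ are real vectors. By (5.1), the derivative of $N$ at $x$ along $x''e_\alpha$ is $-\gamma N$ for $\alpha=0$ and zero for $\alpha\ge1$. These identities can be differentiated in $x'$. Also $\operatorname{tr}(Q(x'')D^2N)=0$, because $N$ is a multiple of $K(|x''|)$ on $x'+\ell(x'')$. Hence (G3) gives, for all real $\tau$,
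$$0\le\operatorname{tr}\big(Q(\tau\xi+x'')D^2N\big)=\tau^2\operatorname{tr}(Q(\xi)D^2N)-2\tau\gamma\,\partial_\xi N .$$
Since $\gamma>0$, this forces $\partial_\xi N=0$. ∎

We regard $N_Vf$ as a function on $\mathbb K^m$, and set $N_{\mathbb K^m}f=0$. Note that $N_{\{0\}}f$ is the tangent at $0$. By (i), if $f\le g$ near a single point of $V$, then $N_Vf\le N_Vg$ everywhere.

**Lemma 5.2.** *Let $u\in\mathcal F$ be nonpositive near $0$. Let $V'=V\oplus\ell$ for a line $\ell\perp V$, and let $z\in V'\setminus V$. Then*
$$\Theta(N_Vu,z)\le\Theta(N_{V'}u,0).$$

*Proof.* Put $N=N_Vu$, and let $U$ be its tangent at $z$. Each $y\in V'$ is the value at $z$ of a local smooth vector field $Y$ with $Y(x)\in V\oplus\ell(x'')$. By Lemma 5.1(i), $Y(|x''|^\gamma N)=0$ in distributions. Rescaling this identity at $z$ gives $\partial_yU=0$. So $U$ is invariant along $V'$.

If $V'=\mathbb K^m$, then $U=0$ and we are done. Otherwise $N_{V'}U=U$. Lemma 5.1(ii) gives $u\le(1-\varepsilon)N$ near $0$. Applied to $N(z+\cdot)$ and the zero subspace, it gives $N\le(1-\varepsilon)U$ near $z$. Therefore
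$$N_{V'}u\le N_{V'}N\le U.$$
Hence $\Theta(N_{V'}u,0)\ge\Theta(U,0)=\Theta(N,z)$. ∎

### 5.2. Proof of Proposition 4.1 for $p>2$

Put $\theta^\Psi(u,x,r)=\Psi(u,x,r)/K(r)$ for $\Psi=M,S$. Following [C], we subtract a constant from $u$ so that both ratios are nondecreasing in $r\in(0,1]$ for all $|x|\le1$.

To see that this is possible, write $\Psi=h(K)$ with $h$ convex. Then $(h/K)'=(Kh'-h)/K^2$, and $Kh'-h$ is nonincreasing for $K<0$. Its value at $K=-1$ is bounded uniformly for $|x|\le1$. Subtracting a large constant from $u$ makes that value nonnegative.

Write $N_i=N_{V_i}u$. For $0\le i<k$, let $y^i_j$ be the projection of $x_j$ onto $V_i$, and let $r^i_j=|x_{j,i+1}|$. Pass to a subsequence along which
$$(x_j-y^i_j)/r_j^i\to z_i\in V_{i+1}\setminus V_i .$$
We claim that
$$u^i_j:=(r^i_j)^\gamma u(y^i_j+r^i_j\,\cdot)\longrightarrow N_i\quad\text{in }L^1_{\rm loc}\qquad(0\le i<k).\tag{5.2}$$

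For $i=0$ this is the definition of $N_0$. Assume it for $i$, with $i+1<k$. We have $r_j^{i+1}/r_j^i\to0$ and $(y^{i+1}_j-y^i_j)/r^i_j\to z_i$. For fixed $R,\delta>0$ and large $j$, monotonicity gives
$$\theta^S(u^{i+1}_j,0,R)\le\theta^S(u,y_j^{i+1},\delta r^i_j)\longrightarrow\theta^S(N_i,z_i,\delta).$$
So the nonpositive functions $u_j^{i+1}$ are precompact. Let $W$ be any limit. Letting $\delta\to0$ and using Lemma 5.2, we get $\theta^S(W,0,R)\le\Theta^S(N_{i+1},0)$. Equivalently,
$$S(W,0,R)\ge S(N_{i+1},0,R)\qquad\text{for all }R>0.$$
On the other hand, $y_j^{i+1}\in V_{i+1}$, so Lemma 5.1 gives $W\le N_{i+1}$. Hence $W=N_{i+1}$, which proves (5.2).

Now use (5.2) with $i=k-1$. For the density that defines $E_c$, and its ratio $\theta$,
$$c\le\theta(u,x_j,\delta r_j^{k-1})\longrightarrow\theta(N_{k-1},z_{k-1},\delta).$$
Letting $\delta\to0$ and using Lemma 5.2 again, we obtain
$$\Theta(N_{V_k}u,0)\ge c.\tag{5.3}$$
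In particular $k<m$. By Lemma 5.1, $\Theta(u,y)\ge c$ for every $y\in V_k\cap B_1$. ∎

### 5.3. Proof of Theorem A(3)

Take $a=0$ and $u\le0$ near $0$. A $\mathbb K$-subspace $V$ lies in $E_c(u)$ near $0$ if and only if $\Theta(N_Vu,0)\ge c$. Sufficiency follows from Lemma 5.1. Necessity follows from (5.3) applied to a suitable sequence in $V$, or from (P3) if $V=\{0\}$. The same criterion applies to $U$.

The inequality $u\le(1-\varepsilon)U$ near $0$ gives $N_Vu\le N_VU$. The inequality $u\le(1-\varepsilon)N_Vu$ near $0$ gives
$$U\le N_Vu,\tag{5.4}$$
and hence $N_VU\le N_Vu$. So $E_c(u)$ and $E_c(U)$ contain the same germs of $\mathbb K$-subspaces at $0$. By Theorem A(2), they agree near $0$. ∎

## 6. Propagation when $p=2$

For $t\in\mathbb R^m$, write $e^t$ for the diagonal matrix with entries $e^{t_i}$. Put $\mathbf 1=(1,\dots,1)$ and
$$\Pi(t)=\{q:|q_i|\le e^{t_i}\text{ for all }i\},\qquad \phi_f(t)=\max_{\Pi(t)}f .$$

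### 6.1. Convexity and rigidity

Let $f$ be smooth near $\mathbf 1$ and let $w\in\mathbb R^m$. Set $f_\alpha(s)=f(\exp(sw_1e_\alpha),\dots,\exp(sw_me_\alpha))$. Since $\sum_{\alpha\ge1}b_\alpha=1=b_0$, the first-order terms in the following sum cancel, and (G3) gives
$$\sum_\alpha b_\alpha f_\alpha''(0)=\operatorname{tr}\big(Q(w)D^2f(\mathbf 1)\big).\tag{6.1}$$

**Lemma 6.1.** *For $f\in\mathcal F$, the function $\phi_f$ is convex on convex open sets where it is defined. If $f$ is entire and bounded above on every set where the coordinates other than $q_i$ are bounded, then $f$ is independent of $q_i$.*

*Proof.* By decreasing approximation, it suffices to prove convexity for smooth $f$. Since $f$ is subharmonic on lines, its maximum on $\Pi(t)$ is attained at a point with all $|q_i|=e^{t_i}$. By (G1) and (G2), we may assume that $t=0$ and that this point is $\mathbf 1$.

Then $f_\alpha''(0)\le0$ for $\alpha\ge1$, so $f_0''(0)\ge0$ by (6.1). Moreover $f_0(s)\le\phi_f(sw)$, with equality at $s=0$. Thus, along every real line, the continuous function $\phi_f$ is touched from below at each point by a function with nonnegative second derivative there. This implies convexity.

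For the last assertion, fix $a$. The function $\phi_{f(a+\cdot)}$ is convex and bounded above in $t_i$, hence independent of $t_i$. Shrinking the polydisc gives $f(a')\le f(a)$ whenever $a'$ differs from $a$ only in the $i$-th coordinate. Now exchange $a$ and $a'$. ∎

The next lemma is where noncommutativity enters. It is false over $\mathbb C$, as $\log|z_2-z_1^2|$ shows.

**Lemma 6.2.** *Let $W\in\mathcal F$ be entire, and let $w_1,\dots,w_m$ be distinct positive numbers. Suppose that $\phi_W(sw)\le\nu s+C$ for all $s\in\mathbb R$. Then $W$ is $\mathbb T$-invariant. In particular $W(\mathbf 1)=\phi_W(0)>-\infty$.*

*Proof.* Convolve with a smooth, compactly supported approximate identity on the group $\mathbb D=\{e^tg:t\in\mathbb R^m,\ g\in\mathbb T\}$. This preserves the hypotheses, with a new $C$. So we may assume that $W$ is smooth where all $q_i\ne0$.

Write $wq=(w_iq_i)_i$. The operator $\mathscr Lf(q)=\operatorname{tr}(Q(wq)D^2f(q))$ commutes with $\mathbb D$. By (6.1), it acts as $\partial_w^2$ on functions of $(\log|q_1|,\dots,\log|q_m|)$. Thus $Z=W-(\nu/w_1)\log|q_1|$ satisfies $\mathscr LZ\ge0$, and
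$$\mathscr Le^Z\ge e^Z\langle Q(wq)\nabla Z,\nabla Z\rangle\ge0.$$

Let $h(t)$ be the $\mathbb T$-average of $e^Z$ over $\{|q_i|=e^{t_i}\text{ for all }i\}$. On each real line $t+\mathbb Rw$, the function $h$ is convex. It is also bounded there by hypothesis, hence constant. The displayed inequality now shows that $dZ$ vanishes on the range of $Q(wq)$.

Let $\mathbb K=\mathbb H$, and identify $\{|q_i|=e^{t_i}\}$ with $Sp(1)^m$. Since $b_1,b_2>0$, the left-invariant fields $X_1=(w_ie_1)_i$ and $X_2=(w_ie_2)_i$ annihilate $Z$. So does $(\operatorname{ad}X_2)^{2l}X_1$, which is a nonzero multiple of $(w_i^{2l+1}e_1)_i$. The numbers $w_i^2$ are distinct and nonzero. By Vandermonde's determinant, these fields span all fields $(a_ie_1)_i$ with $a\in\mathbb R^m$. The same holds with $e_2$ in place of $e_1$. Together they generate $\mathfrak{sp}(1)^m$, so $W$ depends only on the $|q_i|$.

Let $\mathbb K=\mathbb O$. Any two octonions $q_1,q_2$ lie in a quaternion subalgebra $\mathbb H'$. For nonzero $v\in(\mathbb H')^2$ we have $v\mathbb H'\subset\ell(v)=\operatorname{range}Q(v)$. The preceding paragraph, applied in $(\mathbb H')^2$, gives $W(q_1,q_2)=W(|q_1|,|q_2|)$. ∎

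### 6.2. Growth along separated sequences

Fix $u$ as in Proposition 4.1, and put $\phi=\phi_u$. For $w\in[0,\infty)^m$, define
$$\nu(w)=\lim_{s\to\infty}-\phi(-sw)/s .$$
This is the analogue of Kiselman's directional Lelong number [K2]. By convexity the limit exists and is finite, and $\nu$ is positively homogeneous. We have
$$t_j\le0,\quad T_j\to\infty,\quad t_j/T_j\to-w\quad\Longrightarrow\quad\phi(t_j)/T_j\to-\nu(w).\tag{6.2}$$

Indeed, $t_j\le-(1-\varepsilon)T_jw$ coordinatewise for large $j$, which gives the upper bound. For fixed $s>0$ and large $j$, convexity gives
$$\frac{\phi(t_j)-\phi(0)}{T_j}\ge\frac{\phi(st_j/T_j)-\phi(0)}{s}.$$
Letting $j\to\infty$ and then $s\to\infty$ gives the lower bound. A diagonal argument using (6.2) shows that $\nu$ is continuous on $[0,\infty)^m$.

For $x$ with nonzero coordinates, put
$$t(x)=(\log|x_i|)_i,\qquad\Delta(x,R)=\{q:|q_i-x_i|\le e^{-R}|x_i|\text{ for all }i\}.$$
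Call a sequence $x_j$ *separated* if $t_i(x_j)\to-\infty$ for every $i$, and $|t_i(x_j)-t_l(x_j)|\to\infty$ whenever $i\ne l$.

**Proposition 6.3.** *Let $x_j$ be separated, let $T_j\to\infty$, and suppose that $t(x_j)/T_j\to-w\ne0$. Then for every $\beta>0$,*
$$\liminf_{j\to\infty}\ \frac1{T_j}\max_{\Delta(x_j,\beta T_j)}u\ \ge\ -\nu(w).$$

*Proof.* Suppose not. Among all counterexamples, choose one for which $w$ has the largest number of distinct positive entries. Write $\nu=\nu(w)$ and $t_j=t(x_j)$. After passing to a subsequence, $t_j\le0$ and, for some $\delta>0$,
$$\max_{\Delta(x_j,\beta T_j)}u\le-(\nu+\delta)T_j.\tag{6.3}$$
We will construct a counterexample with more distinct positive entries.

*Step 1: adapted coordinates.* Partition the indices into blocks according to the value of $w_i$. There are positive blocks and possibly a zero block. Pass to a subsequence so that, in each positive block, one fixed index maximizes $t_{j,i}$. Call it the *leader* of the block. For $i$ in a positive block, let $\iota(i)$ be its leader. Put $\chi_i=0$ for leaders and $\chi_i=1$ for all other indices.

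Set $\hat t_{j,i}=t_{j,\iota(i)}$ on positive blocks and $\hat t_{j,i}=0$ on the zero block. Let $t'_j=t_j-\hat t_j$. Then
$$\hat t_j\le0,\qquad t'_j\le0,\qquad \hat t_j/T_j\to-w,\qquad t_j'=o(T_j).$$
The vector $t'_j$ vanishes at the leaders. By separation, its other entries tend to $-\infty$.

Define a real affine isomorphism $\Xi$ by
$$\Xi(z)_i=\begin{cases}z_i,&i\text{ a leader},\\ z_{\iota(i)}+z_i,&i\text{ another index of a positive block},\\ 1+z_i,&i\text{ in the zero block}.\end{cases}$$
It commutes with $e^{\lambda\hat t_j}$ for every real $\lambda$. Choose $g_j\in\mathbb T$ with $x_j=g_je^{t_j}\mathbf 1$, and set
$$v_j(z)=u\big(g_je^{t'_j}\Xi(z)\big),\qquad H_j(\lambda,\rho)=\frac1{T_j}\phi_{v_j}(\lambda\hat t_j-\rho T_j\chi)+\lambda\nu\qquad(\lambda,\rho\ge0).$$

By (G2), $v_j\in\mathcal F$. Hence $H_j$ is convex, and $H_j(0,0)\le0$. The map $g_je^{t_j'}\Xi$ sends $\Pi(\lambda\hat t_j-\rho T_j\chi)$ into $\Pi(\lambda\hat t_j+t_j'+(\log2)\mathbf 1)$. By (6.2),
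$$\limsup_jH_j(\lambda,\rho)\le0\qquad(\lambda>0,\ \rho\ge0).\tag{6.4}$$

*Step 2: we show that $\liminf_jH_j(1,1)<0$.* Otherwise $H_j(1,1)\to0$. Convexity and (6.4) then imply that $H_j\to0$ uniformly near $(1,1)$. So the Lipschitz constants of $H_j$ tend to zero on a smaller neighbourhood. Put
$$W_j(z)=v_j(e^{\hat t_j-T_j\chi}z)-\phi_{v_j}(\hat t_j-T_j\chi).$$
Then $\phi_{W_j}(0)=0$, and for fixed $s,\tau\in\mathbb R$,
$$\phi_{W_j}\Big(-\frac{s\hat t_j}{T_j}+\tau\chi\Big)=\nu s+T_j\Big[H_j\Big(1-\frac s{T_j},1-\frac\tau{T_j}\Big)-H_j(1,1)\Big]\longrightarrow\nu s.$$
Hence a subsequence of $W_j$ converges to an entire $W\in\mathcal F$. It satisfies $W\le\nu s$ in the interior of $\Pi(sw+\tau\chi)$ for all $s,\tau$.

By Lemma 6.1, $W$ depends only on the leader coordinates. Their weights are distinct and positive. Assign further distinct positive weights to the other coordinates and apply Lemma 6.2. We get $W(z^*)=W(\mathbf 1)>-\infty$, where $z^*=\mathbf 1-\chi$.

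Let $\mu_j(R)$ be the maximum of $W_j$ on $z^*+\Pi(-R\mathbf 1)$. It is convex in $R$, and $\mu_j(0)\le C$. For fixed $R$, the submean inequality and $L^1_{\rm loc}$ convergence give $\liminf_j\mu_j(R)\ge W(z^*)$. Put $R_j=\beta T_j+1$. Convexity then gives
$$\liminf_j\frac{\mu_j(R_j)}{R_j}\ge\frac{W(z^*)-C}{R}\qquad\text{for every }R>0 .$$
Thus $\mu_j(R_j)\ge-o(T_j)$.

The map $z\mapsto g_je^{t_j}\Xi(e^{-T_j\chi}z)$ sends $z^*$ to $x_j$, and sends $z^*+\Pi(-R_j\mathbf 1)$ into $\Delta(x_j,\beta T_j)$. Therefore
$$\max_{\Delta(x_j,\beta T_j)}u\ge T_j\big(H_j(1,1)-\nu\big)+\mu_j(R_j)\ge-\nu T_j-o(T_j).$$
This contradicts (6.3).

*Step 3: passing to the next scale.* By Step 2, we may assume that $H_j(1,1)\le-2\eta$ for some $\eta>0$. Then $\chi\neq0$, since otherwise $H_j(1,1)=\phi(t_j)/T_j+\nu\to0$.

Hence $T_j':=|t_j'|\to\infty$. Along a subsequence, $t_j'/T_j'\to-w'$, where $w'\ge0$ is nonzero and vanishes at the leaders. Since $\nu(\cdot)$ is continuous and homogeneous, we can fix $\kappa$ so large that $\tilde w=\kappa w+w'$ satisfies
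$$\nu(\tilde w)\le\kappa(\nu+\eta),\qquad\tilde w_i>\tilde w_l\ \text{ whenever }w_i>w_l .$$
Then $\tilde w$ has more distinct positive entries than $w$.

Put $\lambda_j=\kappa T_j'/T_j\to0$ and $\tilde t_j=\lambda_j\hat t_j+t_j'$. Convexity gives $H_j(\lambda_j,\lambda_j)\le-2\eta\lambda_j$. In other words,
$$u\le-\kappa(\nu+2\eta)T_j'\qquad\text{on }\ g_je^{\tilde t_j}\,\Xi\big(\Pi(-\kappa T_j'\chi)\big).$$

Let $y_i=1/2$ on positive blocks and $y_i=1$ on the zero block. Then $\Delta(y,R)\subset\Xi(\Pi(-R\chi))$ for all $R\ge0$. So the points $\tilde x_j=g_je^{\tilde t_j}y$ satisfy
$$t(\tilde x_j)/T_j'\to-\tilde w,\qquad \max_{\Delta(\tilde x_j,\kappa T_j')}u\le-\big(\nu(\tilde w)+\kappa\eta\big)T_j'.$$

The sequence $\tilde x_j$ is separated. All entries of $t(\tilde x_j)$ tend to $-\infty$. Their differences within a block are the same as for $x_j$. Their differences between blocks diverge, because the corresponding entries of $\tilde w$ differ. This counterexample contradicts the choice of $w$. ∎

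### 6.3. Proof of Proposition 4.1 for $p=2$

Since $u\le0$ and $x_j\in E_c(u)$, (P2) gives
$$u(x)\le c\log|x-x_j|\qquad(|x-x_j|\le1).\tag{6.5}$$
Put $R_j=-\log|x_{j,k}|\to\infty$.

Suppose that $k=m$. Then $x_j$ is separated, and along a subsequence $t(x_j)/R_j\to-w\ne0$. By (6.5), $u\le-c\beta R_j$ on $\Delta(x_j,\beta R_j)$. For large $\beta$ this contradicts Proposition 6.3. So $k<m$.

Set $T_j=R_j^2$. Define $y_{j,i}=x_{j,i}$ for $i\le k$, and $y_{j,i}=e^{-T_j-iR_j}$ for $i>k$. The sequence $y_j$ is separated. Also $t(y_j)/T_j\to-w$, where $w_i=0$ for $i\le k$ and $w_i=1$ for $i>k$.

For large $j$, the set $\Delta(y_j,T_j)$ lies in the ball of radius $e^{-T_j}$ about $x_j$. Proposition 6.3 and (6.5) therefore give $\nu(w)\ge c$. By convexity,
$$\phi(-sw)\le\phi(0)-s\nu(w)\le-cs\qquad(s\ge0).$$
Hence $u\le c\log\operatorname{dist}(\cdot,V_k)$ on $\Pi(0)$, and $V_k\cap B_1\subset E_c(u)$. ∎

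This completes the proof of Theorem A.

## 7. The strata, and sharpness

**Proof of Corollary C.** Use $\Theta=\Theta^S$, and fix a ball $B\Subset\Omega$. Finite unions of affine subspaces satisfy the descending chain condition, and $E_c=\bigcap_{c'<c}E_{c'}$. So each $E_c\cap B$ equals $E_{c'}\cap B$ for some rational $c'>0$. Hence only countably many maximal subspaces occur as $c$ varies.

Let $x\in\mathcal S^k(u)\cap B$, and translate $x$ to $0$. The density $c=\Theta(u,0)$ is positive, since otherwise all tangents vanish. Let $V$ be a maximal subspace of $E_c\cap B$ through $0$, and let $U$ be a tangent at $0$. It suffices to show that $U$ is invariant along $V$, because then $\dim V\le k$. We may assume $V\ne\{0\}$, and $u\le0$ near $0$.

If $p>2$, then $U\le N_Vu$ by (5.4). Also $\Theta^S(N_Vu,0)\ge c=\Theta^S(U,0)$ by §5.3. The spherical means therefore agree, and $U=N_Vu$.

If $p=2$, then $\Theta(U,y)\ge c$ for every $y\in V$, by (P2). So $M(U,y,r)-c\log r$ is nondecreasing. By (P3), its limit at infinity is at most $0$. Thus $U\le c\log\operatorname{dist}(\cdot,V)$, and Lemma 6.1 gives the invariance. ∎

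The following examples, for $F=F_{\mathbb K,b}$, show that Theorem A is sharp.

1. **Every finite arrangement occurs.** Let $p\ge2$, and let $A_1,\dots,A_N$ be proper affine $\mathbb K$-subspaces. Then $u=\sum_iK(\operatorname{dist}(\cdot,A_i))$ has $E_1(u)=\bigcup_iA_i$.

2. **The condition $p\ge2$ is needed.** For $1<p<2$, take $u=\max(|q_1|^{2-p},\operatorname{Re}q_2)$. For small $c$, the set $E_c(u)=\{q_1=0,\ \operatorname{Re}q_2\le0\}$ is not analytic.

3. **Part (3) fails for $p=2$.** On $\mathbb K^2$, the function $\max(\log|q_1|,2\log|q_2|)$ has an isolated pole. Its tangent $\log|q_1|$ has a line of poles.

4. **The number of components admits no $L^1$ bound.** Let $p\ge2$, and let $a_1,\dots,a_N\in\mathbb K$ be distinct with $|a_i|<1/4$. On $\mathbb K^2$, the function $\max\big(K(|q_1|),\sum_iK(|q_2-a_i|)\big)$ has $N$ isolated points of density at least $1$. On $B_{1/2}$ it lies between $K(|q_1|)$ and $0$. So the uniform counting bound that [C] proves under strong uniqueness has no analogue for Hopf cones.
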